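\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newenvironment{pf}{\noindent{\sc Proof. }}{\hfill$\Box$\par\medskip}
\newenvironment{pfof}[1]{\par\medskip\noindent{\sc Proof of #1. }}{\hfill$\Box$\par\medskip}
\newcommand{\dof}{\bf\boldmath}
\newcommand{\prob}{\mathbf P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\U}{\mathcal U}

\title{Gaps, Machines, and Bootstrap Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a critical bootstrap percolation model in two dimensions need
not have a metastability constant. We construct a critical update family
whose critical probability $p_c(n)$ on the $n$ by $n$ torus is such that
$$\frac{p_c(n)^\alpha\log n}{(\log\log n)^2}$$
is bounded away from $0$ and $\infty$ but does not converge. The ratio of
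its upper and lower limits can be made as large as we please. The
universality theorem of Bollob\'as, Duminil-Copin, Morris and Smith
therefore cannot be sharpened to an asymptotic formula with a constant
coefficient. The activation time of the origin oscillates in the same way,
and no algorithm can estimate the lower limit to within a constant factor.
\end{abstract}

\section{Introduction}

Let $\U$ be an {\dof update family}, that is, a finite collection of finite
subsets of $\Z^2\setminus\{0\}$, called {\dof rules}. It defines a cellular
automaton in which active sites stay active, and a site $z$ is activated at
time $t+1$ whenever $z+K$ is wholly active at time $t$ for some $K\in\U$.
The sites active at time $0$ are called {\dof occupied}, and each site is
occupied independently with probability $p$. Let $p_c(n)$ be the least $p$
for which the automaton on the torus $(\Z/n\Z)^2$ activates every site with
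probability at least $1/2$.

A unit vector $u$ is {\dof stable} if no rule lies in the half-plane
$\{z:z\cdot u<0\}$. The family is {\dof critical} if every open semicircle
contains a stable direction, and some open semicircle contains only finitely
many \cite{bsu}. A critical family has a {\em difficulty} $\alpha\ge1$ and
is either {\em balanced} or {\em unbalanced}; we recall these notions in
Section \ref{secauto}. Put $\gamma=0$ in the balanced case and $\gamma=2$ in
the unbalanced case. The universality theorem of \cite{bdms} states that
\begin{equation}\label{lambda}
\lambda_n=\frac{p_c(n)^\alpha\log n}{(\log\log n)^\gamma}
\end{equation}
is bounded away from $0$ and $\infty$ as $n\to\infty$. The sharp threshold
problem is to find the limit of $\lambda_n$. We prove that in general there
is none.

\begin{thm}\label{main}
For every $C>1$ there is an unbalanced critical update family with
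$$\limsup_{n\to\infty}\lambda_n\ \ge\ C\liminf_{n\to\infty}\lambda_n\ >\ 0.$$
\end{thm}

The same construction gives two further results.

\paragraph{Application to activation times.}
Run the automaton on $\Z^2$, and let $\tau$ be the time at which the origin
becomes active.

\begin{thm}\label{time}
The family in Theorem \ref{main} can be chosen so that, for some $c>0$, each
of the events
$$\log\tau\le c\,p^{-\alpha}\log^2(1/p),\qquad
  \log\tau\ge Cc\,p^{-\alpha}\log^2(1/p)$$
has probability tending to $1$ along some sequence $p\to0$.
\end{thm}

\paragraph{Application to computability.}
The difficulty of a critical family can be computed from its rules
\cite{hm}. The coefficient in front of the scaling cannot be computed, even
roughly.

\begin{thm}\label{comp}
For no $C>1$ is there an algorithm that takes a critical update family as
input and returns $\liminf_n\lambda_n$ to within a factor $C$.
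\end{thm}

\paragraph{Remarks.}
For the two-neighbor model, $\lambda_n$ was shown to be bounded in
\cite{al}, and to converge to $\pi^2/18$ by Holroyd \cite{h}. Holroyd,
Liggett and Romik \cite{hlr} obtained the limit $\pi^2/(3k(k+1))$ for
threshold $k$ and cross-shaped neighborhoods. Convergence has since been
proved for an anisotropic model \cite{dve}, for the Duarte model
\cite{duarte}, and for a class of isotropic families that includes the
isotropic threshold rules with convex symmetric neighborhoods \cite{dh}. The
general case was left open by \cite{bdms}; see also \cite{morris}. As far as
we know, no critical family without a limit was known. Theorem \ref{main}
concerns the location of the transition and not its width, which is
$o(p_c(n))$ for every critical family by the theorem of Friedgut and Kalai
\cite{fk}.

In \cite{h,hlr} the threshold is determined
by the cost of a nucleation center: a rectangle that grows one line at a
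time and is stopped only by a gap of empty lines. The cost is a sum over
lines. Its terms vary slowly and depend only on the rescaled size of the
rectangle, so it converges to an integral. We also have a nucleation center,
gaps, and a sum over lines, but we make the terms depend on the
outcome of a computation performed inside the rectangle. The explicit
integral of \cite{hlr} is not needed.

The obstacle is monotonicity. A bounded number of extra occupied sites costs
nothing on the scale of $\lambda_n$, yet it can corrupt a computation in the
most favorable way. We exploit the fact that unbalanced models have
nucleation centers that are far wider than they are tall \cite{mountford,veh}.
A corruption that travels upward leaves through the top after touching few
columns. The idea of running a Turing machine inside a monotone automaton is
not ours. Balister, Bollob\'as, Morris and Smith announce in \cite{bbms} that
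for general update families even the exponent in $p_c$ is uncomputable. We
do not use that result.

We do not know whether $\lambda_n$ converges for every balanced family. Our
families are not threshold rules, so the question in \cite{hlr} about other
neighborhoods and thresholds is also unaffected.

\section{Machines}\label{secmach}

This section supplies the computations that will drive the automaton.

A {\dof machine} is a deterministic Turing machine with one two-way tape,
which never halts, and some of whose states are {\dof flagged}. It starts on
a blank tape. Its head is at cell $i_t$ at time $t$, where $i_0=0$ and
$|i_{t+1}-i_t|\le1$. Call an integer $T$ {\dof busy} if the state is flagged
at $T/2$ or more of the times $t\le T$. Call $T$ {\dof quiet} if the state
is flagged at no more than $T^{1/20}$ of these times, and $|i_t|\le T^{1/20}$
for all $t\le T$.

\begin{lemma}\label{machines}
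{\rm(i)} Some machine has infinitely many busy integers and infinitely many
quiet integers.

{\rm(ii)} From any Turing machine $\mathcal N$ one can compute a machine for
which all large $T$ are busy if $\mathcal N$ halts on the empty input, and
all large $T$ are quiet if it does not.
\end{lemma}

\begin{pf}
(i) In stage $j$ the machine lengthens its block of marked cells to
$b=100^j$, and then counts through all binary strings of length $b$. The
states used in odd stages are flagged, and those used in even stages are
not. For large $j$, stage $j$ uses $O(b)$ cells and takes between $2^b$ and
$4^b$ steps, so the earlier stages take $O(2^{b/50})$ steps in all. Hence
the time at which stage $j$ ends is busy for large odd $j$, and quiet for
large even $j$.

(ii) In stage $j$, using $O(j)$ cells and no flagged states, simulate $j$
steps of $\mathcal N$ and then count through all binary strings of length
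$j$. If the simulation halts, remain in a flagged state forever.
\end{pf}

We need to describe a machine in a way that never tests for the absence of
anything. At each time, give every cell visited so far a {\dof symbol}. It
records the letter in the cell, the state of the head if the head is there,
and whether the cell is the leftmost or the rightmost one visited. Unvisited
cells carry no symbol. Let $\Sigma$ be the set of symbols, and let
$\sigma_0$ be the symbol of cell $0$ at time $0$. A symbol is flagged if it
records a flagged state. The run of the machine is generated from $\sigma_0$
by finitely many {\dof instructions} of the following form, where
$\emptyset\ne D\subseteq\{-1,0,1\}$:
\begin{quote}
if cell $i+d$ carries $\rho_d$ at time $t$ for every $d\in D$, then cell $i$
carries $\sigma$ at time $t+1$.
\end{quote}
Indeed, a visited cell reads itself and those neighbors which, according to
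its own symbol, have been visited. A new cell reads only the extreme cell
from which the head is about to step onto it. These instructions produce the
symbols of the run and no others.

\section{Cellular Automata}\label{secauto}

We now build an update family from a machine, and reduce Theorems
\ref{main}--\ref{comp} to two estimates.

\paragraph{Patterns.}
Fix a machine and an even integer $M\ge1000$, and put
$$\alpha=M^2,\qquad R=\alpha M,\qquad r=\alpha+2.$$
Let $\star\notin\Sigma$ be one more symbol, the {\dof beam}. Let
$\Omega=\{M(2^j-1):0\le j<J\}$, with $J$ chosen so that $\Omega$ can be
partitioned into {\dof patterns} $S$, $V$, $X$ and $B_\sigma$
($\sigma\in\Sigma\cup\{\star\}$) of sizes
$$|S|=|B_\sigma|=R,\qquad |V|=\alpha,\qquad |X|=2\alpha+2M.$$
We take $S$ to consist of the largest element $s$ of $\Omega$ together with
the $R-1$ smallest, so $0\in S$. Fix also a pattern $Z\subset S$ with
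$|Z|=20\alpha$. Let
$$m=4s,\qquad \kappa=m/M,\qquad e=(m,0),\qquad f=(0,1).$$
We identify an integer $j$ with the vector $(j,0)$, and write $x(v),y(v)$
for the coordinates of a site $v$. The nonzero differences of $\Omega$ are
distinct, so
\begin{equation}\label{sidon}
|(v+\Omega)\cap(v'+\Omega)|\le1\qquad\text{for }v\ne v'.
\end{equation}
The {\dof sheet} of $v$ is $x(v)$ modulo $M$, and its {\dof class} is $x(v)$
modulo $m$. The intersection in (\ref{sidon}) is empty unless $v$ and $v'$
are in the same row and the same sheet, at distance at most $s$.

A pattern $B$ {\dof appears} at $v$ if all of $v+B$ is active. To
{\dof write} $B$ at $v$ is to activate all of $v+B$. A site is {\dof live}
if $S$ appears at it.

\paragraph{Moves.}
The following moves are available at every site $v$. Each alternative within
them counts as a separate move.
\begin{itemize}
\item {\dof Spread.} If $v-e$ is live, and either $v+f,\ldots,v+rf$ are all
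live or $v-f,\ldots,v-rf$ are all live, write $S$ at $v$.
\item {\dof Push.} If $v-e+jf$ is live for all $0\le j<r$, and $V$ appears
at $v+e+Mi$ for some $0\le i<\kappa$, write $S$ at $v+jf$ for all $0\le j<r$.
\item {\dof Climb.} If $Z$ appears at $v-e$, the site $v+e-f$ is live, and
$B_\star$ appears at $v+e-f+i$ for all $0\le i<M$, write $S$ at $v$.
\item {\dof Signal.} Suppose that $v-i$ and $v-i+e-f$ are both live for some
$0\le i<M$.
\begin{itemize}
\item[(a)] If $X$ appears at $v+e-f$, write $B_{\sigma_0}$ at $v$.
\item[(b)] For any instruction, if $B_{\rho_d}$ appears at $v+(3+d)e-f$ for
all $d\in D$, write $B_\sigma$ at $v$.
\item[(c)] If $B_\rho$ appears at $v+e-f$, where $\rho$ is flagged or
$\rho=\star$, write $B_\star$ at $v$.
\end{itemize}
\end{itemize}
Let $\U$ consist of the sets $I-z$, where $I$ is the set of sites that some
move at $v=0$ requires to be active, and $z$ is a site activated by that
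move. We always have $z\notin I$, so $\U$ is an update family. The sites
that it eventually activates are exactly those obtainable by moves. The
sites involved in one move span at most $5m$ columns and at most $r+1\le m$
rows. After the move, each of these rows contains a live site involved in
the move.

Here is an outline of the mechanism. A droplet is a region of live sites of
one class. It advances to the right until it meets a gap in the occupied
copies of $V$, so the distance it travels is exponential in its height. Each
occupied copy of $X$ inside it starts a run of the machine, which drifts up
and to the left and emits a beam whenever it is flagged. To gain a row
cheaply the droplet needs beams in all $M$ sheets at one place. If its
height is busy, such places occur within distance $p^{-O(\alpha)}$. If its
height is quiet, they are about $p^{-\alpha M}$ apart, and the droplet must
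pay for about $M$ times as many rows.

\paragraph{Criticality.}
The following definitions are from \cite{bdms}. For a rational direction
$u$, let $\alpha^+(u)$ and $\alpha^-(u)$ be the least numbers of sites that
must be added to the half-plane $\{z:z\cdot u<0\}$ in order to activate
infinitely many sites on one half, respectively the other half, of its
boundary line. A stable direction has difficulty $\min\alpha^\pm(u)$ if it
is rational and both numbers are finite, and difficulty $\infty$ otherwise.
Unstable directions have difficulty $0$. The difficulty of $\U$ is the
minimum, over open semicircles, of the largest difficulty in the semicircle.
The family is balanced if some closed semicircle contains no direction of
greater difficulty than this.

\begin{lemma}\label{critical}
The family $\U$ is critical and unbalanced, with difficulty $\alpha$. If all
occupied sites lie in a rectangle, then so do all active sites.
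\end{lemma}

\begin{pf}
Suppose that a move activates $z$. By inspection, it requires at least
$20\alpha$ sites in the row of $z$, at least $\alpha$ sites weakly to the
left of $z$, and at least $\alpha$ weakly to the right. (A spread requires
$r$ sites in the column of $z$. For a signal, use its two live sites and the
choice of $S$.) This proves the last assertion. It also shows that the four
axis directions are stable, with difficulty at least $20\alpha$ for the
vertical ones and at least $\alpha$ for the horizontal ones.

If $u=(u_1,u_2)$ has $u_1>0$ and $u_2\ne0$, then one of the two rules by
which a spread at $v$ activates $v+s$ lies in $\{z:z\cdot u<0\}$. So $(1,0)$
is the only stable direction in the open right semicircle. Its difficulty is
exactly $\alpha$: after adding $e+V$ to the half-plane $\{x<0\}$, a push
followed by spreads makes the whole vertical axis live. Finally, every open
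semicircle contains an axis direction, and every closed semicircle contains
a vertical one.
\end{pf}

\paragraph{The two estimates.}
From now on $p$ is small, and implied constants may depend on $M$ and on the
machine. Put
$$L=\log(1/p),\qquad h=\frac{L}{\kappa p^\alpha},\qquad
\Lambda=\alpha^2Lh.$$

\begin{prop}\label{busy}
Let $T\to\infty$ through busy integers, and let $p=T^{-1/\alpha}$.

{\rm(i)} If $m$ divides $n$ and $\log n\sim400\Lambda$, then the whole torus
is activated with probability tending to $1$.

{\rm(ii)} On $\Z^2$ we have $\prob(\log\tau\le700\Lambda)\to1$.
\end{prop}

\begin{prop}\label{quiet}
Let $T\to\infty$ through quiet integers, and let $p=T^{-1/(\alpha+1)}$.

{\rm(i)} If $\log n\sim M\Lambda/20$, then the whole torus is activated with
probability tending to $0$.

{\rm(ii)} On $\Z^2$ we have $\prob(\log\tau\le M\Lambda/20)\to0$.
\end{prop}

These are proved in Sections \ref{secnuc} and \ref{secgap} respectively.

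\begin{pfof}{Theorems \ref{main} and \ref{time}}
Use the machine of Lemma \ref{machines}(i), with $M\ge14000C$. By Lemma
\ref{critical}, $\gamma=2$ in (\ref{lambda}). If $\log n\sim c\Lambda$ then
$\log\log n\sim\alpha L$, and so
$$\frac{p^\alpha\log n}{(\log\log n)^2}\to\frac c\kappa.$$
The first parts of the two propositions therefore give
$$\liminf\lambda_n\le\frac{400}{\kappa},\qquad
\limsup\lambda_n\ge\frac{M}{20\kappa}.$$
The lower limit is positive by the universality theorem. The second parts
give Theorem \ref{time} with $c=700\alpha^2/\kappa$.
\end{pfof}

\begin{pfof}{Theorem \ref{comp}}
Fix an even $M>8000C^2$. Given $\mathcal N$, compute the machine of Lemma
\ref{machines}(ii), its family $\U$, and $\kappa$. If $\mathcal N$ halts,
then $\liminf\lambda_n\le400/\kappa$ as above. If not, then all large $T$
are quiet, so for every large $n$ we can choose $T$ as in Proposition
\ref{quiet}(i). Hence $\liminf\lambda_n\ge M/(20\kappa)$. An approximation
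within a factor $C$ would distinguish these cases and so decide the halting
problem.
\end{pfof}

\section{Nucleation}\label{secnuc}

Here we establish Proposition \ref{busy} by exhibiting a nucleation center.
Throughout the section $T$ is busy and $p^\alpha=1/T$. Write $[i,y]=ie+yf$.
These sites form one class.

Say that $v$ {\dof has a push} if $v+e+Mj+V$ is occupied for some
$0\le j<\kappa$. By inclusion-exclusion this has probability
$(1+o(1))\kappa p^\alpha$, and different rows are independent. One push
followed by spreads gives the following.
\begin{itemize}
\item[(A)] Suppose that $[i-1,y]$ is live for all $y_1\le y\le y_2$, and
that $[i,y]$ has a push for some $y_1\le y\le y_2-r$. Then $[i,y]$ becomes
live for all $y_1\le y\le y_2$.
\end{itemize}

Suppose that $X$ is occupied at $z+e-f$, and that the live sites needed for
signals are available. Then the signals reproduce the run of the machine,
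with cell $i$ at time $t$ written at $z+(i-3t)e+tf$. If $t$ is a flagged
time, they also write $B_\star$ at $z+(i_t-3t-k)e+(t+k)f$ for
$k=1,2,\ldots$. So a beam reaches the site $u$ if $X$ is occupied at some
site of
$$\Gamma(u)=\big\{u+(3t+k-i_t+1)e-(t+k+1)f:\ t\le T\text{ flagged},\
1\le k\le T\big\}.$$
Since $2t-i_t$ is strictly increasing in $t$, distinct pairs $(t,k)$ give
distinct sites. Thus $|\Gamma(u)|\ge T^2/2$. The copies of $X$ at these
sites are disjoint, so one of them is occupied with probability at least
$$1-(1-p^{2\alpha+2M})^{T^2/2}\ge p^{2M}/4.$$

Let $E(v)$ be the event that $v-e+Z$ is occupied and that, for each
$0\le j<M$, the pattern $X$ is occupied at some site of $\Gamma(v+e-f+j)$.
These $M+1$ conditions involve disjoint sets of sites, so
\begin{equation}\label{row}
\prob(E(v))\ge p^{20\alpha}(p^{2M}/4)^M=4^{-M}T^{-22}.
\end{equation}
The signals needed to bring the beams to the sites $v+e-f+j$, and the live
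sites that they require, lie in the $3T$ rows below $v$ and in the $10mT$
columns to its right. These signals, followed by a climb and then spreads,
give the following.
\begin{itemize}
\item[(B)] Suppose that $E([i,y])$ occurs, that $i_1\ge i+10T$, and that
$[i',y']$ is live whenever $i\le i'\le i_1$ and $y-3T\le y'<y$. Then
$[i',y]$ becomes live for all $i\le i'\le i_1$.
\end{itemize}

\begin{pfof}{Proposition \ref{busy}}
Let $H_0=\lceil30\alpha h\rceil$, so that $3T<H_0<T^3$. Let $F$ be the
intersection of the following increasing events.
\begin{itemize}
\item[$F_1$:] $[0,y]+S$ is occupied for $0\le y<3T$, and $[i,0]$ has a push
for $1\le i\le10T$.
\item[$F_2$:] $E([0,y])$ occurs for $3T\le y\le H_0$.
\item[$F_3$:] For each $1\le i\le T^{28}$, some $[i,y]$ with
$0\le y\le H_0-r$ has a push.
\item[$F_4$:] For each $H_0<y\le T^3$, the event $E([i,y])$ occurs for some
$i$ with $yT^{24}\le i<(y+1)T^{24}$.
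\end{itemize}
On $F_1\cap F_2$, (A) and (B) make $[i,y]$ live for $0\le i\le10T$ and
$0\le y\le H_0$. By $F_3$ and (A), these rows extend to $i=T^{28}$. By
$F_4$, (B) and induction, each row $y$ with $H_0<y\le T^3$ becomes live for
$(y+1)T^{24}\le i\le T^{28}$. So on $F$ the sites $[T^{28},y]$ with
$0\le y\le T^3$ all become live, using only a rectangle with sides
$O(T^{28})$.

We have $\prob(F_1)=p^{O(T)}=e^{-o(\Lambda)}$. Summing the costs (\ref{row})
of the rows, and using Harris' inequality \cite{harris},
$$-\log\prob(F_2)\le(22\alpha L+O(1))H_0=(660+o(1))\Lambda.$$
The event $F_3$ fails with probability at most
$T^{28}\exp(-(1+o(1))\kappa p^\alpha H_0)=T^{-2+o(1)}$. The events
$E([i,y])$ for values of $i$ spaced $20T$ apart are independent, so $F_4$
fails with probability at most $T^3\exp(-4^{-M}T/21)$. Harris' inequality
now gives
\begin{equation}\label{nucleus}
\prob(F)\ge\exp(-(660+o(1))\Lambda).
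\end{equation}
Call a site $v$ {\dof stuck} if none of $v,v+f,\ldots,v+(T^3-r)f$ has a
push. This has probability at most $e^{-T^2}$, and $\Lambda=o(T^2)$.

(i) For each class, the torus has room for
$n^2T^{-O(1)}=e^{(800+o(1))\Lambda}$ independent translates of $F$ in that
class. With probability tending to $1$, one of them occurs in every class,
and no site is stuck. Also with probability tending to $1$, every row
contains, in every class, a site at which $S$ is occupied; the probability
of failure is at most $nm(1-p^R)^{n/m}$. Fix a class. By (A), its live
column travels around the torus, giving at least $r$ consecutive rows in
which the whole class is live. The next row has a live site of this class,
and spreads carry it around the torus. By induction the whole class becomes
live. Since $0\in S$, every site is activated.

(ii) Consider $\lceil e^{690\Lambda}\rceil$ independent translates of $F$ by
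multiples of $e$, placed side by side to the left of the origin. With
probability tending to $1$, one of them occurs, and none of the sites
$[i,0]$ from there to the origin is stuck. By (A) the origin becomes live.
This happens inside a rectangle with fewer than $e^{700\Lambda}$ sites, and
hence in fewer than $e^{700\Lambda}$ steps.
\end{pfof}

\section{Gaps}\label{secgap}

It remains to prove Proposition \ref{quiet}, for which we must exclude every
other way of growing. Throughout the section $T$ is quiet and
$T=p^{-\alpha-1}$. Put
$$H=\lfloor\alpha Mh/40\rfloor,\qquad
W=\lceil p^{-\alpha M/10-5\alpha}\rceil,\qquad Q=[1,3W]\times[1,3H].$$
Note that $3H\le T$. Say that $Q$ is {\dof crossed} if, starting from the
occupied sites in $Q$ alone, one of the following eventually holds:
\begin{itemize}
\item[(a)] at least $H$ rows contain live sites;
\item[(b)] there is an interval of $W$ columns within which any $11m$
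consecutive columns contain a live site.
\end{itemize}

\begin{prop}\label{crossed}
The probability that $Q$ is crossed is at most $p^{5\alpha H}$.
\end{prop}

The passage from this to Proposition \ref{quiet} follows the argument of
Aizenman and Lebowitz \cite{al}.

\begin{pfof}{Proposition \ref{quiet}}
We work on $\Z^2$; for (i), extend the configuration periodically. To each
unoccupied site $z$ that becomes active, assign a move that activates $z$
and whose required sites were all active earlier. The {\dof witness} of $z$
consists of the sites involved in this move, together with the witnesses of
its unoccupied required sites. The moves in a witness can be carried out
starting from the occupied sites in the witness, and they are linked to one
another through common sites. So every row between the top and the bottom of
a witness contains a live site, and so do any $11m$ consecutive columns
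within its horizontal extent.

Call a witness large if it has height at least $H$ or width at least $W$.
Suppose that the origin is unoccupied and becomes active. If its witness is
not large, then the earliest move in it requires an occupied copy of $S$
near the origin. This has probability $O(WHp^R)=o(1)$. Otherwise, among the
large witnesses arising in the recursive definition of the witness of the
origin, take one whose site is activated first. It is the union of one move
and some witnesses that meet this move and are not large. It therefore lies
in a translate of $Q$, and this translate is crossed.

In (i) there are only $n^2$ translates to consider. In (ii), put
$n=e^{M\Lambda/20}$. If $\tau\le n$, then the witness of the origin lies
within distance $O(n)$ of it, so there are $O(n^2)$ translates. Since
$5\alpha HL\sim M\Lambda/8$, in both cases their total contribution is
$$O(n^2)\,p^{5\alpha H}
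=\exp\big((\tfrac1{10}-\tfrac18+o(1))M\Lambda\big)\to0.$$
\end{pfof}

From now on only sites of $Q$ may be occupied, and ``site'' means a site in
one of the rows of $Q$. By Lemma \ref{critical}, all active sites lie in
$Q$. We first describe the signals that have a legitimate origin.

A site $u$ is a {\dof source} if $u+X$ contains at least $2\alpha+M$
occupied sites. The {\dof genuine} pairs $(v,\sigma)$ are generated by the
three kinds of signal, with no liveness condition. That is:
\begin{itemize}
\item $(v,\sigma_0)$ is genuine if $v+e-f$ is a source;
\item for any instruction, $(v,\sigma)$ is genuine if
$(v+(3+d)e-f,\rho_d)$ is genuine for all $d\in D$;
\item $(v,\star)$ is genuine if $(v+e-f,\rho)$ is genuine, where $\rho$ is
flagged or $\rho=\star$.
\end{itemize}
A site is {\dof hot} if it belongs to a genuine pair. The sources from which
a hot site is derived lie in its own class, between $m$ and $4mT$ columns to
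its right.

A site $u$ is {\dof special} if $u+\Omega$ contains at least $R/2$ occupied
sites, or if at least $M/2$ hot sites lie in the row of $u$ within distance
$s$ of $u$. A column is special if it contains a special site. This depends
only on the occupied sites within $5mT$ columns. In particular there are at
most $4W$ columns that can be special. Call a set of columns
{\dof separated} if any two of them are more than $10mT$ apart. Separated
columns are special independently.

\begin{lemma}\label{special}
Each column is special with probability at most $p^{\alpha M/4}$.
\end{lemma}

Let $c$ be a sheet and $Y$ a set of rows. An integer $x_0$ is a {\dof gap}
for $(c,Y)$ if the following hold.
\begin{itemize}
\item[(G1)] There is no site $u$ of sheet $c$, with $y(u)\in Y$ and
$x_0+m\le x(u)<x_0+4m$, such that $u+V$ is occupied.
\item[(G2)] No column in $[x_0,x_0+3m]$ has $r$ consecutive occupied sites.
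\item[(G3)] No column in $[x_0,x_0+5mT]$ contains a source.
\end{itemize}

\begin{lemma}\label{gaps}
Fix $0<b\le\alpha M/40$ and let $\ell_b=p^{-4b-3\alpha}$. With probability
at least $1-\exp(-p^{-3\alpha/2})$, for every sheet $c$ and every set $Y$ of
at most $bh$ rows, every interval of length $\ell_b$ contains a gap for
$(c,Y)$.
\end{lemma}

The next two lemmas are deterministic. A {\dof history} is a finite sequence
of steps, starting with no active sites, in which each step either activates
one occupied site or performs a move whose required sites are already
active.

\begin{lemma}\label{shield}
Consider a history in which all live sites of sheet $c$ lie in rows of $Y$.
Suppose that $x_0$ is a gap for $(c,Y)$, that $x_1\ge x_0+4m$, and that no
column in $[x_0,x_1+6mT]$ is special. Let $u$ be a site of sheet $c$ with
$x_0+m\le x(u)\le x_1$. Then $u$ is not live in this history, and $B_\star$
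appears at $u$ only if $u$ is hot.
\end{lemma}

For a history, let $n_y$ be the number of classes that have a live site in
row $y$ at the end, and define its {\dof weight} to be
$\sum_y\min(n_y,M)$. Call a site $u$ {\dof loaded} if $u+Z$ contains at
least $19\alpha$ occupied sites.

\begin{lemma}\label{loaded}
For a history of weight $N$ there are $N$ distinct loaded sites, at most $M$
in each row, each of which is either special or equal to $v-e$ for some
climb at $v$ in the history.
\end{lemma}

We assume the four lemmas for the moment.

\begin{pfof}{Proposition \ref{crossed}}
We may assume that the conclusion of Lemma \ref{gaps} holds for
$b=\alpha/10$ and for $b=\alpha M/40$. Write
$\ell=\ell_{\alpha/10}=p^{-17\alpha/5}$.

Suppose that (a) holds. One step increases the weight by at most $rM$, so
there is a history whose weight lies between $H$ and $2H$. Let $Y_c$ be the
set of rows with a live site of sheet $c$ in this history. Then
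$\sum_c|Y_c|\le2H$. Hence more than $M/2$ sheets satisfy
$|Y_c|\le4H/M\le\alpha h/10$; call these sheets short.

Consider a climb at $v$ in this history, and put $u=v+e-f$. We claim that
there is a special column within distance $3\ell$ of $u$. Suppose not. For
each short sheet $c$, choose a gap for $(c,Y_c)$ in
$[x(u)-2\ell,x(u)-\ell]$, and apply Lemma \ref{shield} with $x_1=x(u)+M$.
Since $B_\star$ appears at $u+i$ for all $0\le i<M$, more than $M/2$ of
these sites are hot. Thus $u$ is special, a contradiction.

By Lemma \ref{loaded}, there are now $H$ loaded sites, at most $M$ in each
row, each within $3\ell+2m$ of a special column. Choose such a column for
each of them, and pass to a maximal separated subset. We obtain $j\le H$
separated special columns such that each of the $H$ loaded sites is within
$4\ell$ of one of them.

Fix $j\le H$ separated columns. They are all special with probability at
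most $p^{j\alpha M/4}$. At most $9\ell T^2$ sites lie within $4\ell$ of
them. Given $H$ loaded sites with at most $M$ in each row, (\ref{sidon})
shows that each has at least $19\alpha-M\ge18\alpha$ occupied sites in its
copy of $Z$ that belong to none of the other copies. So such loaded sites
exist near the given columns with probability at most
$$\big(9\ell T^2\,2^{20\alpha}p^{18\alpha}\big)^H\le p^{12\alpha H}.$$
The probability that two events both occur is at most the geometric mean of
their probabilities. Summing over the choices of columns, the contribution
of (a) is at most
$$\sum_{j=1}^H\big(4Wp^{\alpha M/8}\big)^j\,p^{6\alpha H}\le p^{6\alpha H}.$$

Now suppose that (a) fails. The probability that there are $H$ separated
special columns is at most $(4Wp^{\alpha M/4})^H\le p^{\alpha MH/8}$, so
assume that there are not. Then the special columns are covered by fewer
than $H$ intervals of length $20mT$. Put $\ell'=\ell_{\alpha M/40}$. Since
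$W\ge\ell'p^{-2\alpha}$, any $W$ consecutive columns include an interval of
length $3\ell'$ with no special column. Take a history that activates
everything possible. Each sheet has live sites in fewer than
$H\le\alpha Mh/40$ rows, so it has a gap, for its set of rows, in the first
third of this interval. By Lemma \ref{shield}, the middle third has no live
sites outside its first $m+1$ columns. So (b) fails too.

In total, $Q$ is crossed with probability at most
$$p^{6\alpha H}+p^{\alpha MH/8}+2\exp(-p^{-3\alpha/2})\le p^{5\alpha H}.$$
\end{pfof}

The four lemmas are proved next, in order.

\begin{pfof}{Lemma \ref{special}}
Since $T$ is quiet, the tape symbols derived from a single source $u$ lie in
$u+\mathcal A_0$, where
$$\mathcal A_0=\big\{(i-3t-1)e+(t+1)f:\ 0\le t\le T,\ |i|\le T^{1/20}\big\}.$$
This source also yields at most $T^{1/20}$ beams, each with at most $T$
sites. So all the hot sites derived from $u$ alone lie in $u+\mathcal A$,
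for a fixed set $\mathcal A$ of size $O(T^{21/20})$. The set
$\mathcal D=\mathcal A_0-\mathcal A_0+\{je:|j|\le2\}$ also has size
$O(T^{21/20})$.

Let $(v,\sigma)$ be genuine. If it can be derived from a single source, then
$v-\mathcal A$ contains a source. If it cannot, consider a lowest pair in
its derivation that cannot. This pair comes from an instruction that reads
tape symbols derived from two different sources $u,u'$. Then
$u'-u\in\mathcal D$, and $u$ is one of $O(T^2)$ possible sites. Thus each
hot site is accounted for by one source, in one of $O(T^{21/20})$ positions,
or by two sources, in one of $O(T^{61/20})$ positions. These sources lie in
the class of the hot site.

Fix a site $w$, and suppose that $M/2$ hot sites lie in its row within
distance $s$. There are $O(1)$ choices for them, and they lie in different
classes because $2s<m$. The sources accounting for them are therefore
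distinct, and there are at most $M$ of them. By (\ref{sidon}), each of these
sources has at least $2\alpha$ occupied sites in its copy of $X$ that belong
to none of the other copies. The probability of all this is
$$O(1)\big(T^{21/20}p^{2\alpha}+T^{61/20}p^{4\alpha}\big)^{M/2}
=O\big(p^{9\alpha M/20}\big).$$
The other way for $w$ to be special has probability $O(p^{R/2})$. Now sum
over the at most $T$ sites of a column.
\end{pfof}

\begin{pfof}{Lemma \ref{gaps}}
Fix $c$, $Y$ and $x_0$. Condition (G2) fails with probability
$O(Tp^r)=O(p)$, and (G3) fails with probability
$O(T^2p^{2\alpha+M})=O(p^{M-2})$. Condition (G1) concerns at most
$3\kappa bh$ sites $u$. All of these conditions are decreasing, so by
Harris' inequality $x_0$ is a gap with probability at least
$$\tfrac12(1-p^\alpha)^{3\kappa bh}\ge p^{4b}.$$
Values of $x_0$ more than $6mT$ apart give independent events. So a given
interval of length $\ell_b$ has no gap with probability at most
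$$\exp\Big(-\frac{p^{4b}\ell_b}{7mT}\Big)
=\exp\Big(-\frac{p^{-2\alpha+1}}{7m}\Big).$$
Every $x_0$ more than $6mT$ columns from $Q$ is a gap. The number of choices
of $c$, $Y$ and the interval that matter is therefore
$O(2^TW)=\exp(O(p^{-\alpha-1}))$, and the union bound completes the proof.
\end{pfof}

\begin{pfof}{Lemma \ref{shield}}
Let $\phi(v)=x(v)+5my(v)$ and $\phi_0=x_1+m+5mT$. Let $\mathcal Z$ be the
set of sites $v$ of sheet $c$ with $x(v)\ge x_0$ and $\phi(v)\le\phi_0$. No
site of $\mathcal Z$ is special. We prove the following by induction along
the history.
\begin{itemize}
\item[$(*)$] The pattern $S$ is not written at any $v\in\mathcal Z$, and
$B_\sigma$ is written at $v\in\mathcal Z$ only if $(v,\sigma)$ is genuine.
\end{itemize}

Suppose that $(*)$ holds so far. Let $z\in\mathcal Z$ be active but not
occupied, with $x(z)\ge x_0+s$. It was activated by writing a pattern at a
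site of the same row and sheet, at most $s$ columns to its left. That site
is in $\mathcal Z$, so
\begin{equation}\label{origin}
z\in v'+B_\sigma\quad\text{for some genuine pair }(v',\sigma).
\end{equation}
Call a site $u$ of sheet $c$ {\dof interior} if $x(u)\ge x_0+s$ and
$\phi(u)+s\le\phi_0$. Then (\ref{origin}) applies to every active unoccupied
site of $u+\Omega$. As $u$ is not special, there are fewer than $M/2$
possible sites $v'\ne u$, and each accounts for at most one site of
$u+\Omega$, by (\ref{sidon}). Moreover $u+\Omega$ has fewer than $R/2$
occupied sites, and $R/2+M/2<R$. Hence, for interior $u$:
\begin{itemize}
\item[(1)] $u$ is not live;
\item[(2)] if $B_\sigma$ appears at $u$, then $(u,\sigma)$ is genuine;
\item[(3)] if $X$ appears at $u$, then $u$ is a source.
\end{itemize}

Now suppose that the next move writes a pattern at $v\in\mathcal Z$. The
sites $v+je-f$ with $1\le j\le4$ are interior, since $4m+s\le5m$. If the
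move is a signal, then (2) and (3) show that it writes a genuine pair. It is
not a climb, because $v+e-f$ is not live. If $x(v)\ge x_0+2m$, then $v-e$ is
interior and so not live, and the move is neither a spread nor a push.

The remaining case is a spread or a push with $x_0\le x(v)<x_0+2m$. By (G3)
there are no hot sites in the columns $[x_0,x_0+5m]$. All sites of sheet $c$
in these columns belong to $\mathcal Z$. So by (\ref{origin}), every active
site of sheet $c$ in the columns $[x_0+s,x_0+5m]$ is occupied. A spread at
$v$ requires $r$ consecutive active sites in the column $x(v)+s$, contrary
to (G2). A push requires $V$ to appear at a site $u$ of sheet $c$ with
$x_0+m\le x(u)<x_0+4m$, in a row that contains a live site of sheet $c$.
This is contrary to (G1).

This proves $(*)$. Every site $u$ in the statement of the lemma is interior,
so (1) and (2) give the result.
\end{pfof}

\begin{pfof}{Lemma \ref{loaded}}
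Fix a row $y$, and consider the first $\min(n_y,M)$ classes to acquire a
live site in this row, breaking ties arbitrarily. For one of these classes,
let $v$ be such a live site at the first step when there is one.

Before this step, at most $M-1$ classes have live sites in the row. A site
at which $S$ has been written is live, and a site at which some $B_\sigma$
has been written is at most $M-1$ columns to the right of a live site. The
present step writes at no more than one site of the row. So the sites of the
row at which anything has been written, up to and including this step, lie
in at most $M^2=\alpha$ classes. For any site $u$ in the row, each class has
at most one site within distance $s$ of $u$. By (\ref{sidon}), if $S$ has
not been written at $u$ itself, then at most $\alpha$ active sites of $u+S$
are unoccupied.

If $S$ has not been written at $v$, we take $u=v$ and find that $v$ is
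loaded, and also special, since $R-\alpha\ge R/2$. Otherwise $S$ was written
at $v$ in the present step. The move was a climb, since a spread or a push
needs $v-e$ to be live already. So $Z$ appears at $v-e$. The pattern $S$ has
not been written at $v-e$, since that would have made it live earlier.
Taking $u=v-e$, we find that $v-e$ is loaded.

In each case the loaded site lies in the given row and class, so the sites
obtained are distinct.
\end{pfof}

\end{document}
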